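\documentclass[11pt]{amsproc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmo}{Theorem}
\newtheorem*{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rema}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
\newcommand{\Disk}{\mathsf{Disk}}
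\newcommand{\RMod}{\mathsf{RMod}}
\newcommand{\smin}{\smallsetminus}
\newcommand{\co}{\colon}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator*{\colim}{colim}

\title[Embedding calculus and orientable 4-manifolds]{Embedding calculus does not detect smooth structures on orientable 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Embedding calculus and factorization homology see a smooth $4$-manifold only through its presheaf of framed configuration spaces. We show that for a connected manifold which is orientable or noncompact, this presheaf depends only on the homeomorphism type, whatever the fundamental group. The reason is that the map
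\[ \ZZ/2=\pi_3\big(\Top(4)/\Or(4)\big)\longrightarrow \pi_3\big(\Aut(E_4)/\Or(4)\big) \]
is zero. To prove this we compare $\CP^2$ with the Chern manifold, using a Galois automorphism of the $2$-complete little $2$-disk operad.
\end{abstract}

\maketitle

\section{Introduction}

A smooth $d$-manifold $M$ determines a presheaf $\Emb(-,M)$ on the category $\Disk_d$ of finite disjoint unions of copies of $\RR^d$ and smooth embeddings between them. Its values are the framed configuration spaces of $M$. Embedding calculus, introduced in \cite{We,GoW} and recast in these terms in \cite{BW13}, approximates a space of embeddings $\Emb(M,N)$ by the space $T_\infty\Emb(M,N)$ of derived maps between the two presheaves. Factorization homology \cite{HA,AF} pairs the presheaf with a symmetric monoidal functor $A$ on $\Disk_d$ to produce an invariant $\int_MA$. In both theories it is a basic problem to decide how much of the smooth structure of $M$ is remembered. We solve this problem for orientable manifolds of dimension $4$.

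In this dimension the problem goes back to a question of Viro about spaces of knots, taken up by Arone and Szymik \cite{AS}. Knudsen and Kupers \cite{KnK} proved that the presheaf depends only on the topological manifold $M$ together with the lift of its tangent microbundle from $B\Top(4)$ to $B\Or(4)$. They concluded that homeomorphic compact simply connected $4$-manifolds have equivalent presheaves. For a general homeomorphism $f\co M\to M'$ the two lifts differ by the Casson--Sullivan invariant $\cs(f)\in H^3(M;\ZZ/2)$, and their argument needs this class to vanish. It does not always vanish; see \cite{Ga} for compact examples, or take Freedman's fake $S^3\times\RR$. The coefficient group is $\pi_3(\Top(4)/\Or(4))$, so the remaining case asks whether embedding calculus detects Rokhlin's invariant.

The presheaf in fact depends only on the lift of the tangent bundle of \emph{operads}, from $B\Aut(E_4)$ to $B\Or(4)$; compare \cite{BW18,KK}. Here $\Aut(E_4)$ is the space of derived automorphisms of the little $4$-disk operad. Our main result says that Rokhlin's invariant is lost in the passage from microbundles to operads.

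\begin{thmo} \emph{(= Theorem~\ref{main}.)}
The map $\Top(4)/\Or(4)\to\Aut(E_4)/\Or(4)$ is zero on $\pi_3$.
\end{thmo}

Obstruction theory turns this into a statement about manifolds.

\begin{thmo} \emph{(= Corollary~\ref{presheaves}.)}
Let $M$ and $M'$ be homeomorphic connected smooth $4$-manifolds which are orientable or noncompact. Then $\Emb(-,M)\simeq\Emb(-,M')$ as presheaves on $\Disk_4$. In particular $\int_MA\simeq\int_{M'}A$ for every $\Disk_4$-algebra $A$.
\end{thmo}

The equivalence is integral and holds in all arities at once. For a homeomorphism $f$ of closed nonorientable manifolds we show that $f$ respects the operadic lifts if and only if $w_1\cup\cs(f)=0$ (Theorem~\ref{homeo}). There are also consequences for submanifolds.

\begin{coro} \emph{(= Corollaries~\ref{homologyspheres} and \ref{surfaces}.)}
For every integral homology $3$-sphere $\Sigma$, including the Poincar\'e sphere, the space $T_\infty\Emb(\Sigma,\RR^4)$ is nonempty. Two smooth embeddings of a closed surface $F$ in a smooth $4$-manifold $N$ which are topologically ambient isotopic lie in the same component of $T_\infty\Emb(F,N)$.
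\end{coro}

The proof compares $\CP^2$ with the Chern manifold $X$, the homotopy $\CP^2$ with nonzero Kirby--Siebenmann invariant. The Kervaire--Milnor congruence \cite{KM}, in its topological form, rules out a locally flat sphere representing a generator of $H_2(X)$. It does not rule out one representing three times a generator, and we show that this class contains a sphere in the sense of embedding calculus. Its normal bundle has Euler number $9$. An automorphism of degree $9$ of the $2$-complete $E_2$ operad trades this bundle for the one with Euler number $1$. The result is a $2$-adic formal embedding of the punctured $\CP^2$ in $X$. We show that its complement is a disk, and that the puncture can therefore be filled in. This gives a $2$-adic relation involving the Kirby--Siebenmann class. The arity tower of G\"oppl and Weiss \cite{GW} and a rational calculation of Fresse, Turchin and Willwacher \cite{FTW} then make the relation integral.

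\smallskip
The closest result in higher dimensions is due to Krannich, Kupers and Mezher \cite{KKM}. Using finite residuals of mapping class groups, they show that arity truncations of the presheaf do not detect the Milnor spheres of dimension $4k+3\geq7$.

Several of our tools have precedents. Galois actions on the completed $E_n$ operads were constructed by Boavida de Brito and Horel \cite{BH}, and we apply them to line bundles as in Sullivan's proof of the Adams conjecture \cite{Su}. Complements were described as homotopy limits by Tillmann and Weiss \cite{TW} in codimension at least $3$. Filling in a puncture is a variant of the Alexander trick for configuration categories \cite{BW18}. The vanishing of the higher obstructions for our sphere parallels a theorem of Conant and Teichner on grope concordance \cite{CT}.

\section{Operads, modules and completions}

This section fixes notation and collects the results from the literature on which we depend. We work with $\infty$-categories throughout. Operad means $\infty$-operad \cite{HA}, and all limits, colimits, fibers and mapping spaces are derived. Manifolds have no boundary unless we say so.

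\subsection{Families of operads}

\begin{defi}\label{families}
An operad is \emph{reduced} if it has one color up to equivalence and its spaces of nullary and unary operations are contractible. A \emph{family} over a space $B$ is a functor from $B$ to reduced operads. It has a \emph{total operad}, whose space of colors is $B$.
\end{defi}

By \cite[2.3.4.4]{HA} every unital operad whose unary operations are invertible arises in this way, and a map of total operads is the same as a map of base spaces covered by a fiberwise map.

\begin{exam}
An $\RR^d$-bundle $\xi$ determines a family $E_\xi$ of $E_d$ operads, whose space of $k$-ary operations over a point $b$ is the ordered configuration space $\Conf_k(\xi_b)$ \cite[\S5.4.2]{HA}. The universal case is a map
\[ j\co B\Top(d)\to B\Aut(E_d). \]
For a topological manifold $M$ let $\EE_M$ be the total operad of $E_{TM}$ \cite[\S5.4.5]{HA}. It is functorial for open embeddings. The total operad $\EE^{\Or}$ of the universal family over $B\Or(d)$ is the operad of smooth embeddings $\coprod\RR^d\to\RR^d$. A smooth structure on $M$ gives a fiberwise equivalence
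\[ t_M\co\EE_M\to\EE^{\Or}, \]
which is the same as a lift of $M\to B\Aut(E_d)$ to $B\Or(d)$.
\end{exam}

\begin{defi}
A (right) \emph{module} over a unital operad $\cO$ is a presheaf of spaces on the symmetric monoidal envelope of $\cO$. Thus it is evaluated on finite tuples of colors. It is \emph{unital} if its value on the empty tuple is contractible.
\end{defi}

Modules form a presentably symmetric monoidal category $\RMod(\cO)$ under Day convolution. We identify colors, and tuples of colors, with the modules which they represent. Then $\cO$ is a full suboperad of $\RMod(\cO)$. A map of operads $\phi$ induces a symmetric monoidal left adjoint $\phi_!$ on modules.

\begin{exam}\label{tautological}
The operad $\EE_M$ has a unital module $Y_M$ whose value on $(x_1,\dots,x_k)$ is the fiber of $\Conf_k(M)\to M^k$ over that point. Its category of elements is the category $\Disk_{/M}$ of finite disjoint unions of disks embedded in $M$. The pair $(\EE_M,Y_M)$ depends only on the topological manifold $M$. If $M$ is smooth, then $\Disk_{/M}$ can be formed with smooth disks and is also the category of elements of $\Emb(-,M)$. Writing both presheaves as colimits of representables over this category, we obtain
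\[ \Emb(-,M)\simeq (t_M)_!\,Y_M. \]
Conversely, $Y_M(x_1,\dots,x_k)$ is a fiber of $\Emb(\coprod_k\RR^d,M)\to\Emb(\RR^d,M)^k$. So for $d$-manifolds $M$ and $N$, a point of $T_\infty\Emb(M,N)$ determines a vector bundle map $TM\to TN$, hence an operad map $\theta\co\EE_M\to\EE_N$, and also a module map $\theta_!Y_M\to Y_N$.
\end{exam}

\begin{lem}\label{descent}
Let $(V_i)$ be an increasing family of open subsets of a smooth manifold $M$, indexed by a poset, and let $k\leq\infty$. Suppose that for each finite $F\subset M$ with at most $k$ elements the poset $\{i\mid F\subset V_i\}$ is nonempty and cofiltered. Then $\colim\Emb(-,V_i)\to\Emb(-,M)$ is an equivalence in arities $\leq k$. The same is true of $\colim Y_{V_i}\to Y_M$, where the $Y_{V_i}$ are pushed forward to $\RMod(\EE_M)$.
\end{lem}

\begin{proof}
In arity $n\leq k$ both maps are pulled back from $\colim\Conf_n(V_i)\to\Conf_n(M)$. This is an equivalence by the Seifert--van Kampen theorem \cite[A.3.1]{HA}.
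\end{proof}

\begin{exam}\label{bundle}
Let $\pi\co N\to S$ be the projection of a smooth vector bundle $\nu$. The lemma applies with $k=\infty$ to the open sets $D\subset S$ which are finite disjoint unions of disks, and also to their preimages $\pi^{-1}D\subset N$. The assignment $D\mapsto\pi^{-1}D$ defines a map $i_\nu\co\EE_S\to\EE_N$, given fiberwise by the inclusion $E_{TS}\to E_{\nu\oplus TS}$. We conclude that
\[ (i_\nu)_!Y_S\simeq Y_N. \]
\end{exam}

\begin{thm}\label{fact}
Let $M$ be a connected smooth manifold and $\mathsf C$ a presentably symmetric monoidal category.
\begin{enumerate}
\item[(a)] \emph{\cite[Cor.~3.22]{AF}} The category $\Disk_{/M}$ is sifted.
\item[(b)] \emph{\cite[5.4.5.9]{HA}, \cite{KSW}} Operad maps $\EE_M\to\mathsf C$ are the same as locally constant factorization algebras on $M$. If $M$ is open in $\RR^d$, they are also the same as prefactorization algebras on the round open balls in $M$ which invert all inclusions of balls.
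\item[(c)] \emph{\cite[Thm.~C]{KSW}} A constructible factorization algebra on $[0,\infty)$ is the same as an associative algebra with a pointed left module. A constructible factorization algebra on $(\RR^d,0)$ is the same as a locally constant one on $\RR^d\smin0$, together with a constructible extension to $[0,\infty)$ of its pushforward along the norm.
\end{enumerate}
\end{thm}

\subsection{Completions}

Fix a prime $p$. For a space $K$ let $K^\wedge$ be its $p$-profinite completion \cite{DAG}, and let $\hat K=|K^\wedge|$ be the underlying space. The functor $(-)^\wedge$ is left adjoint to $|-|$ and preserves finite products. For nilpotent $K$ of finite type, $\hat K$ is the usual $p$-completion. We write $C^*$ for cochains with coefficients in $\FF_p$.

\begin{lem}\label{mandell}
Let $I$ be a sifted category and $(P_i)$ a contravariant diagram on $I$ of $p$-completions of simply connected spaces of finite type. If the unit $\FF_p\to\colim C^*(P_i)$ is an equivalence, then $\lim P_i$ is contractible. If $Q$ is another such completion and $Q\to\lim P_i$ induces an equivalence $\colim C^*(P_i)\to C^*(Q)$, then $Q\to\lim P_i$ is an equivalence.
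\end{lem}

\begin{proof}
By Mandell's theorem \cite{Ma}, each of these spaces $P$ is naturally the space of maps of $E_\infty$-algebras from $C^*(P)\otimes\bar\FF_p$ to $\bar\FF_p$. Sifted colimits of $E_\infty$-algebras are computed on underlying complexes.
\end{proof}

A reduced operad in $p$-profinite spaces is a contravariant functor on the tree category $\Omega$ which satisfies the Segal condition and is terminal on the trivial tree and on the corollas of arity $0$ and $1$. See \cite{HM} for the comparison of the dendroidal description of operads with Lurie's. We put
\[ \Gamma=\Aut(E_2^\wedge),\qquad H_p=\Aut(\hat E_4), \]
and we write $j_p\co B\Top(4)\to BH_p$ for the map induced by $j$. The \emph{degree} of an element of $\Gamma$ is its effect on $\pi_1\hat E_2(2)=\ZZ_p$.

\begin{lem}\label{adams}
For each integer $\lambda$ prime to $p$ there is $\sigma\in\Gamma$ of degree $\lambda$. For the universal complex line bundle $L$ there is an equivalence of families $\sigma_L\co E_L^\wedge\to E_{L^\lambda}^\wedge$ which is $\sigma$ over the base point.
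\end{lem}

\begin{proof}
The spaces $\hat E_2(k)$ are the classifying spaces of the pro-$p$ pure braid groups. The Grothendieck--Teichm\"uller group acts on $E_2^\wedge$, and the degree is given by the cyclotomic character, which is onto $\ZZ_p^\times$ \cite{Dr,Ho,BH}. This provides $\sigma$.

The space $\Gamma$ is a union of components of $\Map(E_2,\hat E_2)$, so it is a $1$-type. A loop in it consists of natural automorphisms of the maps of groupoids $E_2(k)\to\hat E_2(k)$, compatible with composition. For $k\geq2$ the groupoid $E_2(k)$ is connected and contains a composite of binary operations. So the loop is determined by its value on one binary operation, that is, the evaluation $\pi_1\Gamma\to\ZZ_p$ is injective. It follows that conjugation by $\sigma$ multiplies the loop of rotations by $\lambda$. Since $B\Gamma$ is a $2$-type, pointed maps $\CP^\infty\to B\Gamma$ are classified by their effect on $\pi_2$. This gives $\sigma_L$.
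\end{proof}

By pullback we obtain $\sigma_L$ for every line bundle. To use these maps in dimension $4$ we need additivity. Taking products of embeddings gives an equivalence $E_2\otimes E_2\to E_4$ \cite[5.1.2.2]{HA}, which is equivariant for the subgroup $\SO(2)\wr\Sigma_2$ of $\SO(4)$.

\begin{lem}\label{additivity}
The action of $\SO(2)\wr\Sigma_2$ on $\hat E_4$ extends to an action of $\Gamma\wr\Sigma_2$. The inclusion $\hat E_2\to\hat E_4$ of the second factor is equivariant for $\Gamma\times\Gamma$, with the first factor acting trivially on the source. If $\sigma\otimes\sigma'\in H_p$ denotes the action of $(\sigma,\sigma')$, then $\sigma\otimes\sigma'=\sigma\sigma'\otimes1$ in $\pi_0H_p$.
\end{lem}

\begin{proof}
Let $P$, $Q$, $R$ be reduced operads in $p$-profinite spaces. For trees $T$, $T'$ let $R^{T,T'}$ be the limit of $R$ weighted by the dendroidal nerve of the operad $\Omega(T)\otimes\Omega(T')$, so that
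\[ |R^{T,T'}|=\Map(\Omega(T)\otimes\Omega(T'),|R|). \]
Let $\Bi(P,Q;R)$ be the space of maps $P_T\times Q_{T'}\to R^{T,T'}$ natural in $T$ and $T'$. It is functorial in all three variables and symmetric in $P$ and $Q$.

Every operad is the canonical colimit of the tree operads mapping to it, and $\otimes$ preserves colimits in each variable. Since completion is a left adjoint which preserves products, we get
\[ \Bi(P_0^\wedge,Q_0^\wedge;R)\simeq\Map(P_0\otimes Q_0,|R|) \]
for reduced operads $P_0$, $Q_0$ in spaces, naturally and symmetrically. Hence $\Bi(E_2^\wedge,E_2^\wedge;-)$ is corepresented by $E_4^\wedge$, and the Yoneda lemma gives the action. The second assertion follows from functoriality with respect to the map from the initial reduced operad $E_0^\wedge$ to $E_2^\wedge$ in the first variable. Finally, $1\otimes\sigma'$ is conjugate to $\sigma'\otimes1$ by the interchange of the two planes, which lies in the connected group $\SO(4)$.
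\end{proof}

\section{The Kirby--Siebenmann class}

\subsection{Reduction to the prime 2}

The stabilization $\Top(4)/\Or(4)\to\Top/\Or$ is $5$-connected \cite[8.7A]{FQ}. So $\Top(4)/\Or(4)$ is $2$-connected, with $\pi_3=\ZZ/2$ and $\pi_4=0$. In the exact sequence
\[ \pi_4B\SO(4)\longrightarrow\pi_4B\STop(4)\xrightarrow{\ \ks\ }\pi_3(\Top(4)/\Or(4)) \]
the boundary map is the Kirby--Siebenmann number. Let $\Aut(E_4)/\Or(4)$ denote the fiber of $B\Or(4)\to B\Aut(E_4)$.

\begin{thm}\label{main}
The map $\pi_3(\Top(4)/\Or(4))\to\pi_3(\Aut(E_4)/\Or(4))$ is zero.
\end{thm}

We first reduce this to the following $2$-adic statement, in which $e$ is the Euler number.

\begin{prop}\label{twoadic}
There is $z\in\pi_4B\STop(4)$ with $\ks(z)=1$, $e(z)=0$ and $j_2(z)=0$.
\end{prop}

The reduction uses the filtration of mapping spaces by arity. We write $\Map_k$ for the space of maps between operads truncated to arities $\leq k$.

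\begin{thm} \emph{\cite{GW}}\label{tower}
Let $Q$ be a reduced operad. Then $\Map(E_4,Q)\simeq\lim_k\Map_k(E_4,Q)$, and $\Map_1(E_4,Q)$ is contractible. Each fiber of $\Map_k(E_4,Q)\to\Map_{k-1}(E_4,Q)$ is a space of sections, prescribed on the boundary, of a fibration over the compact manifold $FM_4(k)/\Sigma_k$. Here $FM_4$ is the Fulton--MacPherson operad. The fibers of this fibration are total fibers of the cube $I\mapsto Q(I)$, for $I\subset\{1,\dots,k\}$.
\end{thm}

\begin{lem}\label{hasse}
Let $w\in\pi_4B\Aut(E_4)$. Suppose that for every prime $p$ the image of $w$ in $\pi_4BH_p$ has finite order prime to $p$. Then $w=0$.
\end{lem}

\begin{proof}
Let $(Q,\Lambda)$ be $(\hat E_4,\ZZ_p)$ or $(E_4^{\QQ},\QQ)$. The total fiber of the $k$-cube for $E_4$ is the total fiber of the split $(k-1)$-cube $I\mapsto\bigvee_IS^3$. It is simply connected with finitely generated homotopy groups, and replacing $E_4$ by $Q$ tensors these groups with $\Lambda$. By induction over the cells of $FM_4(k)/\Sigma_k$ and the five lemma, the groups $\pi_i$ of the section spaces in Theorem~\ref{tower} are finitely generated for $i\geq2$ and behave in the same way. By induction on $k$ we find, for $i\geq3$, that
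\[ G_{i,k}=\pi_i(\Map_k(E_4,E_4),\mathrm{id}) \]
is finitely generated and that $\pi_i\Map_k(E_4,Q)\cong G_{i,k}\otimes\Lambda$. (For the rational case compare \cite{KK2}.)

Regard $w$ as an element of $\pi_3\Map(E_4,E_4)$. By assumption it vanishes in $G_{3,k}\otimes\ZZ_p$ for all $p$, hence in $G_{3,k}$. So it lies in the subgroup $\lim^1_kG_{4,k}$, and it suffices to show that this is zero.

By \cite[Cor.~5]{FTW} the group $\pi_4\Map(E_4,E_4^\QQ)$ is the graph homology $H_4(\mathrm{GC}^2_4)$. In loop order $1$ this homology lives in degrees $3,-1,-5,\dots$. In loop order $g\geq2$ it is computed by graphs whose vertices are at least trivalent. Such a graph has $n\leq 3g-3$ edges and degree $4g-n\geq5$. Hence $H_4(\mathrm{GC}^2_4)=0$, and therefore $\lim_k(G_{4,k}\otimes\QQ)=0$. A tower of finite-dimensional vector spaces with zero limit is pro-zero. So for each $k$ the image of $G_{4,l}\to G_{4,k}$ is finite when $l$ is large. The tower $(G_{4,k})$ is thus Mittag-Leffler.
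\end{proof}

\begin{lem}\label{puppe}
Let $F$ be a connected $2$-complex, let $P=F\cup_\alpha D^4$ and let $q\co P\to S^4$ be the collapse. If $a,b\in\pi_4B$ and $aq\simeq bq$ as pointed maps, then $a-b=\beta\circ\Sigma\alpha$ for some $\beta\co\Sigma F\to B$.
\end{lem}

\begin{proof}
By the Puppe sequence, $a$ and $b$ lie in one orbit of $[\Sigma F,B]$, which acts through the coaction $S^4\to S^4\vee\Sigma F$. Since $\Sigma F$ is simply connected, we have $\pi_4(S^4\vee\Sigma F)=\pi_4S^4\oplus\pi_4\Sigma F$. In these terms the coaction is $(1,\pm\Sigma\alpha)$.
\end{proof}

From now on $L$ is the line bundle of degree $1$ on $\CP^2$ and $S=\CP^1\subset\CP^2$.

\begin{lem}\label{odd}
Let $p$ be odd. If $v\in\pi_4B\SO(4)$ and $e(v)=0$, then $6j_p(v)=0$.
\end{lem}

\begin{proof}
The classes with Euler number zero form an infinite cyclic group, generated by a class $v_1$ with Pontryagin number $4$. The real bundles $L^2\oplus\CC$ and $L^4\oplus\CC$ are trivial on $S$. They have Euler number $0$ and Pontryagin numbers $4$ and $16$. So they are the pullbacks of $v_1$ and $4v_1$ along $q\co\CP^2\to S^4$.

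Choose $\sigma$ of degree $2$. The equivalence $\sigma_{L^2}\otimes\sigma^{-1}\co\hat E_{L^2\oplus\CC}\to\hat E_{L^4\oplus\CC}$ is $\sigma\otimes\sigma^{-1}$ over the base point, which is trivial in $\pi_0H_p$ by Lemma~\ref{additivity}. Hence $j_p(v_1)q\simeq j_p(4v_1)q$ as pointed maps. By Lemma~\ref{puppe}, $3j_p(v_1)$ factors through the suspended Hopf map, which has order $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Proposition~\ref{twoadic}]
The class $2z$ comes from $\pi_4B\SO(4)$ and has Euler number zero. So $j_p(3z)$ is killed by $4$ for odd $p$, while $j_2(3z)=0$. Lemma~\ref{hasse} gives $j(3z)=0$. As $\ks(3z)=1$, the theorem follows from the naturality of the boundary map.
\end{proof}

\subsection{The Galois action on linear classes}

Until the end of Section~\ref{sec-fill} we take $p=2$ and fix $\sigma\in\Gamma$ of degree $3$. Put
\[ s=\sigma\otimes\sigma=\sigma^2\otimes1\ \in\ \pi_0H_2=\pi_1BH_2. \]

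\begin{lem}\label{linear}
For all $x\in\pi_4B\Un(2)$ we have $s\cdot j_2(x)=9j_2(x)$.
\end{lem}

\begin{proof}
Let $W=\Un(1)\wr\Sigma_2\subset\Un(2)$, let $V$ be the standard representation, and let $\psi\co W\to W$ be the homomorphism which cubes both circle coordinates. Apply the functor $K\mapsto(K\times K)_{h\Sigma_2}$ to the homotopy of maps $\CP^\infty\to B\Gamma$ in Lemma~\ref{adams}. By Lemma~\ref{additivity} we obtain an equivalence $\hat E_V\to\hat E_{\psi^*V}$ of families over $BW$ which is $s$ over the base point.

The fiber of $BW\to B\Un(2)$ is $F=\Un(2)/W=\RP^2$. Since $\pi_3BW=\pi_4BW=0$, the boundary map $\pi_4B\Un(2)\to\pi_3F$ is an isomorphism. The target is generated by the composite $\alpha$ of the Hopf map $\eta$ with the covering $\varpi\co S^2\to\RP^2$. Extend $F\to BW$ over $P=F\cup_\alpha D^4$. The pullback of $V$ to $P$ is then $q^*x_0$ for a generator $x_0$ of $\pi_4B\Un(2)$.

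Since $\det\psi^*V=(\det V)^3$, the bundle $\psi^*V$ is also trivial on the $2$-complex $F$. So its pullback to $P$ is $q^*x_1$ for some $x_1\in\pi_4B\Un(2)$. The map $\psi$ multiplies $H^4(BW;\QQ)$ by $9$, and comparing second Chern classes gives $x_1=9x_0$. We conclude that $(s\cdot j_2x_0)q\simeq j_2(9x_0)q$ as pointed maps.

By Lemma~\ref{puppe} it remains to show that $\Sigma\alpha=0$. The group $\pi_3\Sigma\RP^2$ is generated by the Hopf map of the bottom cell. The class $\Sigma\varpi$ attaches the top cell of $\Sigma\RP^3$, and $Sq^2$ vanishes on $H^1(\RP^3;\FF_2)$. So $\Sigma\varpi=2\beta$ for some $\beta$. As $\Sigma\eta$ is a suspension and has order $2$, we get $\Sigma\alpha=(2\beta)\circ\Sigma\eta=\beta\circ(2\Sigma\eta)=0$.
\end{proof}

\subsection{A formal sphere in the Chern manifold}

Attach a $2$-handle to $D^4$ along a trefoil with framing $1$, and let $Z$ be the interior of the resulting smooth manifold. Its boundary is a homology sphere with Rokhlin invariant $1$, which bounds a contractible topological manifold \cite{Fr}. The union is the Chern manifold $X$. Thus $Z\simeq S^2$ is open in $X\simeq\CP^2$, and $\ks(X)=1$. We orient both so that the intersection form is positive.

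\begin{prop}\label{sphere}
The space $T_\infty\Emb(S,Z)$ has a point whose underlying map $S\to Z$ represents three times a generator of $H_2(Z)$.
\end{prop}

\begin{proof}
We first construct a point in the third stage of the tower and then lift it.

Three parallel copies of the core of the handle bound the $(3,3)$-cable of the trefoil. Two oriented band moves turn this link into the $(3,2)$-cable. If $\Delta$ is the Alexander polynomial of the trefoil, then that of the cable is $\Delta(t)\Delta(t^3)$. So its second Conway coefficient $v_2$ is $1+9=10$. The stevedore knot is slice and has $v_2=-2$. Adding five copies of it, we obtain a concordant knot $K$ with $v_2(K)=0$. Carry out the band moves and the concordance in a collar of $\partial D^4$. We get a smaller ball $B\subset Z$ and a smooth disk $D_+$ in $Z\smin\operatorname{int}B$, with boundary $K$, representing three times a generator of $H_2(Z,B)$.

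Write $B=(S^3\times[0,1])\cup B_-$, and let $D_-\subset B_-$ be a standard disk with unknotted boundary $K'$. We arrange that $K,K'\co S^1\to S^3$ are the closures of long knots by the same arc $J\subset S^1$. Let $\mathcal U$ be the poset of open subsets of $S^1$ which consist of an arc containing $J$ and at most three further arcs. Long knots with the same $v_2$ lie in the same component of the third stage of the embedding calculus tower \cite{BCSS,BCKS}. A path between them gives a point of
\[ \lim_{V\in\mathcal U}\ \{\text{smooth isotopies from $K|_V$ to $K'|_V$}\}, \]
where we may take the isotopies to be stationary near both ends.

Write $S=D_+\cup(S^1\times[0,1])\cup D_-$. The trace of such an isotopy, together with the two disks, is an embedding in $Z$ of the open set
\[ V'=\operatorname{int}D_+\cup(V\times[0,1])\cup\operatorname{int}D_-\ \subset\ S. \]
So we have a point of $\lim_V\Emb(V',Z)$. Lemma~\ref{descent} applies to the sets $V'$ with $k=3$, and gives
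\[ \lim_V T_3\Emb(V',Z)\simeq T_3\Emb(S,Z). \]
We have therefore found a point in $T_3\Emb(S,Z)$. All the embeddings used are fixed on $\operatorname{int}D_+$ and send the rest of $V'$ into $B$, so this point has the required homology class.

Now let $k\geq4$. We claim that every point of $T_{k-1}\Emb(S,Z)$ lifts to $T_k\Emb(S,Z)$. By \cite[\S\S8--9]{We} (see also \cite{KK}), a lift is a section of a fibration over $\Conf_k(S)/\Sigma_k$ which is prescribed outside a compact set. The fibration is pulled back from the $\Sigma_k$-homotopy orbits of
\[ \Conf_k(Z)\longrightarrow\lim_{I\subsetneq\{1,\dots,k\}}\Conf_I(Z). \]
Its fiber $F$ is the total fiber of the $(k-1)$-cube formed by the complements in $Z$ of the subsets of a set of $k-1$ points. This is the cube $I\mapsto S^2\vee\bigvee_IS^3$. Let $x_1,\dots,x_{k-1}$ be the classes of small oriented $3$-spheres about the points. By the Hilton--Milnor theorem $F$ is $(2k-2)$-connected, and $\pi_{2k-1}F$ is spanned by the Whitehead product
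\[ u=[\dots[[x_1,x_2],x_3],\dots,x_{k-1}] \]
and the products obtained from it by permuting the indices.

The displayed limit is simply connected, so the local system $\pi_{2k-1}F$ is given by an action of $\Sigma_k$. The subgroup $\Sigma_{k-1}$ acts through diffeomorphisms of $Z$ isotopic to the identity, so it permutes the $x_i$ without signs. The base $\Conf_k(S)/\Sigma_k$ is a connected oriented manifold of dimension $2k$. The only obstruction to a section therefore lies in
\[ H^{2k}_c\big(\Conf_k(S)/\Sigma_k;\pi_{2k-1}F\big)\cong(\pi_{2k-1}F)_{\Sigma_k}. \]
This group of coinvariants is generated by $u$. In it we have $2u=0$ by antisymmetry, and $3u=0$ by the Jacobi identity in $x_1,x_2,x_3$. So it vanishes. Lifting successively we obtain a point of the limit.
\end{proof}

This point has an underlying map $a\co S\to Z$, covered by a bundle monomorphism $TS\to TZ$. Let $\nu$ be its normal bundle and $\pi\co N\to S$ the projection of $\nu$. We orient $\nu$ by means of $a^*TZ\cong\nu\oplus TS$.

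\begin{lem}\label{thicken}
The point extends to a point of $T_\infty\Emb(N,Z)$, and $\nu\cong L^9|_S$.
\end{lem}

\begin{proof}
By Example~\ref{bundle}, the restriction $T_\infty\Emb(N,Z)\to T_\infty\Emb(S,Z)$ is the limit over $D$ of the maps $\Emb(\pi^{-1}D,Z)\to\Emb(D,Z)$. The fiber of the latter over an embedding is the space of isomorphisms from $\nu|_D$ to its normal bundle. In the limit, the fiber over our point is the space of automorphisms of $\nu$. We take the identity.

In arities $1$ and $2$ the resulting map of presheaves gives a map of pairs
\[ (N\times N,\Conf_2N)\to(Z\times Z,\Conf_2Z) \]
which is homotopic to $a\pi\times a\pi$ on $N\times N$. It preserves the Thom class of the diagonal. Indeed this can be tested on a chart $\RR^4\to N$, and there the map of presheaves is an embedding by the Yoneda lemma. So $a\pi$ preserves intersection numbers, and $\nu$ has Euler number $3^2$.
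\end{proof}

\subsection{The relation}\label{subsec-relation}

The spaces of operations of $\EE_X$ and the values of $Y_X$ are connected nilpotent spaces of finite type. Completing all of them at $2$ gives an operad $\cO$ and a module $Y$, with maps $\kappa\co\EE_X\to\cO$ and $\kappa_!Y_X\to Y$. Since $X$ is simply connected, the space of colors of $\cO$ is $\hat X$, and $\kappa$ is fiberwise the completion $E_4\to\hat E_4$.

Let $U$ be the complement of the point $[1:0:0]$ in $\CP^2$, and take for $S$ the line $z_0=0$. Then $U$ is the total space of $L|_S$. The next theorem will be proved in Section~\ref{sec-fill}.

\begin{thm}\label{fill}
Let $\phi\co\EE_U\to\cO$ be a map of operads whose underlying map $U\to\hat X$ is an isomorphism on $H_2(-;\FF_2)$. If there is a module map $\phi_!Y_U\to Y$, then $\phi$ extends over $\EE_{\CP^2}$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{twoadic}]
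We have $TS=L^2|_S$. Over $S$ there are isomorphisms
\[ h\co T\CP^2\to L\oplus L^2,\qquad h'\co a^*TX\to L^9\oplus L^2, \]
where $h$ is complex linear and $h'$ comes from Lemma~\ref{thicken}. Over all of $\CP^2$ there is the equivalence
\[ \tilde s=(\sigma_{L^3}\circ\sigma_L)\otimes1\co\hat E_{L\oplus L^2}\to\hat E_{L^9\oplus L^2}, \]
which is $s$ over the base point. Define $\phi\co\EE_U\to\cO$ to be the map covering $U\simeq S\xrightarrow{a}X\to\hat X$ which is fiberwise the completion followed by $(h')^{-1}\circ\tilde s\circ h$.

By Lemma~\ref{thicken} and Example~\ref{tautological} we have an operad map $\theta\co\EE_N\to\EE_X$, given fiberwise by $(h')^{-1}$, and a module map $\theta_!Y_N\to Y_X$. By Lemma~\ref{additivity}, $\tilde s$ commutes with the inclusions of $\hat E_{L^2}$. Hence $\phi\circ i_L\simeq\kappa\circ\theta\circ i_\nu$ as maps from $\EE_S$ to $\cO$. Example~\ref{bundle} now gives
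\[ \phi_!Y_U\simeq(\phi\, i_L)_!Y_S\simeq(\kappa\,\theta\, i_\nu)_!Y_S\simeq\kappa_!\theta_!Y_N\longrightarrow Y. \]
As $3$ is odd, Theorem~\ref{fill} applies, and $\phi$ extends over $\EE_{\CP^2}$.

The groups $\pi_3$ and $\pi_4$ of $X$ and of $\hat X$ vanish. So $a$ extends to a map $g\co\CP^2\to X$, necessarily of degree $9$, and we may assume that the extension of $\phi$ covers $g$. Its fiberwise completion $\bar\phi$ is an equivalence, because it is one over $S$. By construction the square
\[
\begin{tikzcd}
\hat E_{T\CP^2}\arrow[r,"h"]\arrow[d,"\bar\phi"'] & \hat E_{L\oplus L^2}\arrow[d,"\tilde s"]\\
\hat E_{g^*TX}\arrow[r,"h'"] & \hat E_{L^9\oplus L^2}
\end{tikzcd}
\]
commutes over $S$, and its vertical maps are defined over all of $\CP^2$.

Two bundles on $\CP^2=S\cup D^4$ which are identified over $S$ have a difference class in $\pi_4$ of the classifying space. Let $x\in\pi_4B\Un(2)$ be the difference class of $T\CP^2$ and $L\oplus L^2$ with respect to $h$. Let $y\in\pi_4B\STop(4)$ be that of $g^*TX$ and $L^9\oplus L^2$ with respect to $h'$. The square and Lemma~\ref{linear} show that
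\[ j_2(y)=s\cdot j_2(x)=9j_2(x). \]
So $z=y-9x$ satisfies $j_2(z)=0$. Moreover $\ks(z)=\ks(y)=9\ks(X)=1$. Finally $e(x)=3-2=1$ and $e(y)=27-18=9$, so that $e(z)=0$.
\end{proof}

\begin{rema}
The relation can be tested in arity $2$. The Pontryagin number of $z$ is $(27-85)-9(3-5)=-40$. The class of the underlying spherical fibration in $\pi_4BG=\ZZ/24$ is $p_1/2+12\ks=-8$. This vanishes $2$-adically, as it must, and it would not if $\ks(z)$ were zero. It also shows that the factor $3$ in the proof of Theorem~\ref{main} is needed.
\end{rema}

\section{Filling in a puncture}\label{sec-fill}

In this section we prove Theorem~\ref{fill}. We keep the notation of \S\ref{subsec-relation} and fix a module map $f\co\phi_!Y_U\to Y$. We first show that the complement of $f$ is represented by a color of $\cO$. We then place that color at the puncture.

\subsection{Complements}

For an $\cO$-module $A$ let $A[k]$ be the colimit of $A(x_1,\dots,x_k)$ over $(x_1,\dots,x_k)\in\hat X^k$. It is a space over $\hat X^k$ whose fibers are the values of $A$. So a module map is an equivalence if it is one on each $A[k]$. The space $Y[k]$ is the completion of $\Conf_k(X)$, and for a color $c$ we have $c[k]\simeq\hat E_4(k)$.

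\begin{defi}
Let $A$ be a unital module. The \emph{complement} of a map $b\co A\to Y$ is the unital module $C(b)$ whose value on a tuple of colors $T$ is
\[ C(b)(T)=\fib_b\big(\Map(A\otimes T,Y)\to\Map(A,Y)\big). \]
\end{defi}

Suppose that $A$ is a tuple of $n$ colors. Then $b$ is a point of $Y[n]$, and $C(b)[k]$ is the fiber of $Y[n+k]\to Y[n]$ over it. As $Y[n]$ is connected, $b$ can be deformed to a configuration $F\subset X$. Then $C(b)[k]$ becomes the completion of the simply connected space $\Conf_k(X\smin F)$.

The module $\phi_!Y_U$ is the colimit of the tuples $\phi(D)$, for $D$ in $\Disk_{/U}$. Let $f_D$ be the restriction of $f$ to $\phi(D)$. Then $C(f)=\lim_DC(f_D)$. The indexing category is sifted, hence weakly contractible, and so
\[ C(f)[k]\simeq\lim_DC(f_D)[k]. \]
We abbreviate $P_D=C(f_D)[1]$.

\begin{lem}\label{contractible}
The unit $\FF_2\to\colim_DC^*(P_D)$ is an equivalence, and $C(f)[1]$ is contractible.
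\end{lem}

\begin{proof}
Let $\Phi(D)$ be the fiber of $C^*(\hat X)\to C^*(P_D)$. After deforming $f_D$ to a configuration $F$, it becomes $C^*(X,X\smin F)$. By excision, $\Phi(D)$ is therefore the direct sum of the values of $\Phi$ on the components of $D$. The single disks form a subcategory of $\Disk_{/U}$ which is equivalent to the space $U$, and its slice over $D$ is equivalent to the set $\pi_0D$. So $\Phi$ is the left Kan extension of its restriction to this subcategory.

That restriction is pulled back from the local system on $\hat X$ whose value at $x\in X$ is $C^*(X,X\smin x)\simeq\Sigma^{-4}\FF_2$. Hence the map $\colim\Phi\to C^*(\hat X)$ factors as
\[ \Sigma^{-4}C_*(U)\longrightarrow\Sigma^{-4}C_*(\hat X)\longrightarrow C^*(\hat X). \]
The first map is induced by $U\to\hat X$. The second is the Poincar\'e duality equivalence of $X$. By hypothesis $H_*(U)\to H_*(\hat X)$ is injective with cokernel $H_4(\hat X)$. So the cofiber $\colim_DC^*(P_D)$ has one-dimensional cohomology, generated by the image of $H^0(\hat X)$. Now apply Lemma~\ref{mandell}.
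\end{proof}

A point of $C(f)[1]$ consists of a color $c$ and a module map $c\to C(f)$. We choose one.

\begin{lem}\label{color}
The map $c\to C(f)$ is an equivalence.
\end{lem}

\begin{proof}
We show by induction that $c[k]\to C(f)[k]$ is an equivalence. For $k\leq1$ both sides are contractible. For the step from $k$ to $k+1$, fix a point $v\in c[k]$. Let $Q$ be the fiber of $c[k+1]\to c[k]$ over $v$, and let $P'_D$ be the fiber of $C(f_D)[k+1]\to C(f_D)[k]$ over the image of $v$. We must show that $Q\to\lim_DP'_D$ is an equivalence.

Forgetting the first $k$ points gives a square, natural in $D$:
\[
\begin{tikzcd}
Q\arrow[r]\arrow[d] & P'_D\arrow[d]\\
{c[1]}\arrow[r] & P_D.
\end{tikzcd}
\]
For fixed $D$ it depends only on $v$ and on the map $\phi(D)\otimes c\to Y$, and these data range over connected spaces. We may therefore compute it using a configuration $F\subset X$, a disk $\RR^4\subset X\smin F$ and a configuration $F'\subset\RR^4$. It is then the completion of the square with rows $\RR^4\smin F'\to X\smin(F\cup F')$ and $\RR^4\to X\smin F$. By excision it induces a cartesian square of cochain complexes.

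Pass to the colimit over $D$. The lower row induces an equivalence by Lemma~\ref{contractible}. Hence so does the upper row, that is, $\colim_DC^*(P'_D)\simeq C^*(Q)$. Lemma~\ref{mandell} completes the step.
\end{proof}

\subsection{The cone}

\begin{proof}[Proof of Theorem~\ref{fill}]
By Theorem~\ref{fact}(b), the composite $\EE_U\to\cO\to\RMod(\cO)$ defines a locally constant factorization algebra $\cF$ on $U$. Its value on an open set $V$ is the pushforward of $Y_V$, which is unital. Define
\[ r\co\CP^2\to[0,\infty],\qquad r[z_0:z_1:z_2]=|(z_1,z_2)|/|z_0|. \]
Then $U=r^{-1}(0,\infty]$, and on $\CC^2=r^{-1}[0,\infty)$ the map $r$ is the norm. The pushforward $r_*\cF$ is a constructible factorization algebra on $(0,\infty]$. It amounts to an associative algebra $R=\cF(\CC^2\smin0)$ and a pointed right $R$-module $A=\cF(U)=\phi_!Y_U$ in $\RMod(\cO)$. Consequently the internal mapping object $\underline{\Map}(A,Y)$ is a left $R$-module. It is pointed by $f$.

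The inclusion of unital modules into pointed modules is symmetric monoidal. It has a right adjoint, which sends a pointed module $G$ to
\[ T\mapsto\fib\big(G(T)\to G(\emptyset)\big). \]
This right adjoint is lax symmetric monoidal. It fixes $R$ and sends $\underline{\Map}(A,Y)$ to $C(f)$. Hence $C(f)$ is a pointed left $R$-module.

By Theorem~\ref{fact}(c), the restriction of $\cF$ to $\CC^2\smin0$ now extends to a constructible factorization algebra on $(\CC^2,0)$, whose value on any round ball containing $0$ is equivalent to $C(f)$. By Lemma~\ref{color} its values on all round balls are colors of $\cO$. All maps between colors are invertible, so it inverts all inclusions of balls. By Theorem~\ref{fact}(b) it defines an operad map $\EE_{\CC^2}\to\RMod(\cO)$. This map lands in the full suboperad $\cO$ and agrees with $\phi$ over $\CC^2\smin0$.

Maps from a total operad to $\cO$ are the sections of a fibration over its space of colors. So the two maps glue to a map $\EE_{\CP^2}\to\cO$.
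\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Application}

It remains to pass from $\pi_3$ to manifolds. Two lifts of a map $M\to B\Top(4)$ to $B\Or(4)$ have a primary difference class in $H^3(M;\ZZ/2)$. For a $4$-manifold $M$ they are homotopic if this class vanishes, since $\pi_4(\Top(4)/\Or(4))=0$. If $f\co M\to M'$ is a homeomorphism of smooth $4$-manifolds, then $\cs(f)$ is the difference class of the lifts $TM$ and $f^*TM'$.

\subsection{Homeomorphisms of smooth 4-manifolds}

\begin{thm}\label{homeo}
Let $f\co M\to M'$ be a homeomorphism of connected smooth $4$-manifolds. The operad maps $t_M$ and $t_{M'}\circ\EE_f$ from $\EE_M$ to $\EE^{\Or}$ are homotopic if and only if $\cs(f)$ is the reduction of an integral class. This always holds if $M$ is orientable or noncompact. If $M$ is closed and nonorientable, it holds if and only if $w_1(M)\cup\cs(f)=0$.
\end{thm}

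\begin{proof}
The two operad maps are homotopic exactly when $TM$ and $f^*TM'$ are homotopic as lifts of $M\to B\Aut(E_4)$.

Suppose that $\cs(f)$ has an integral lift. Since $S^3\to K(\ZZ,3)$ is $4$-connected, this lift is pulled back along a smooth map $M\to S^3$. The preimage of a regular value is a properly embedded $1$-manifold $\gamma$ with a closed tubular neighborhood $\gamma\times D^3$. Trivialize $TM$ on this neighborhood. There, lifts over $B\Top(4)$ become maps to $\Top(4)/\Or(4)$, lifts over $B\Aut(E_4)$ become maps to $\Aut(E_4)/\Or(4)$, and $TM$ becomes the constant map. Modify the lift $TM$ on $\gamma\times D^3$ by
\[ \gamma\times D^3\longrightarrow D^3/\partial D^3\longrightarrow\Top(4)/\Or(4), \]
where the second map generates $\pi_3$. The new lift differs from $TM$ by $\cs(f)$, so it is homotopic to $f^*TM'$. By Theorem~\ref{main} the second map is nullhomotopic in $\Aut(E_4)/\Or(4)$. So over $B\Aut(E_4)$ the new lift is also homotopic to $TM$.

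Conversely, suppose that the two lifts are homotopic over $B\Aut(E_4)$. The action on $E_4(2)\simeq S^3$ factors the map $B\Top(4)\to BG$ through $B\Aut(E_4)$. So the class $\cs(f)\in H^3(M;\ZZ/2)=[M,\Top/\Or]$ vanishes in $[M,G/\Or]$. It is therefore pulled back from the class in $H^3(\Omega(G/\Top);\ZZ/2)$ obtained by looping $\ks\in H^4(G/\Top;\ZZ/2)$. The $4$-type of $G/\Top$ is $K(\ZZ/2,2)\times K(\ZZ,4)$ \cite{KS}. Hence $H^4(G/\Top;\ZZ/2)$ is spanned by a square and the reduction of an integral class. Looping kills the square, so $\cs(f)$ has an integral lift.

Finally, the obstruction to an integral lift is a $2$-torsion class in $H^4(M;\ZZ)$. This group is torsion free unless $M$ is closed and nonorientable. In that case it maps isomorphically to $H^4(M;\ZZ/2)$, and the obstruction is $Sq^1\cs(f)=w_1(M)\cup\cs(f)$.
\end{proof}

\begin{cor}\label{presheaves}
Let $M$ and $M'$ be homeomorphic connected smooth $4$-manifolds which are orientable or noncompact. Then $\Emb(-,M)\simeq\Emb(-,M')$ as presheaves on $\Disk_4$. In particular $T_\infty\Emb(M,M')$ contains an invertible element, and $\int_MA\simeq\int_{M'}A$ naturally in the $\Disk_4$-algebra $A$.
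\end{cor}

\begin{proof}
For any homeomorphism $f$, Theorem~\ref{homeo} and Example~\ref{tautological} give
\[ \Emb(-,M)\simeq(t_M)_!Y_M\simeq(t_{M'})_!(\EE_f)_!Y_M\simeq(t_{M'})_!Y_{M'}\simeq\Emb(-,M'). \]
Factorization homology is the coend of this presheaf with $A$.
\end{proof}

The same proof applies to closed nonorientable manifolds when $w_1\cup\cs(f)=0$. When this number is nonzero, Theorem~\ref{homeo} concerns the given homeomorphism only; we make no claim about other equivalences of presheaves.

\subsection{Submanifolds}

\begin{cor}\label{homologyspheres}
For every integral homology $3$-sphere $\Sigma$ the spaces $T_\infty\Emb(\Sigma\times\RR,\RR^4)$ and $T_\infty\Emb(\Sigma,\RR^4)$ are nonempty.
\end{cor}

\begin{proof}
By \cite{Fr}, $\Sigma$ bounds a contractible topological manifold, whose double is homeomorphic to $S^4$. So $\Sigma\times\RR$ is homeomorphic to an open subset of $\RR^4$. Apply Corollary~\ref{presheaves}, and restrict to $\Sigma$.
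\end{proof}

If $\Sigma$ has Rokhlin invariant $1$, then it has no smooth embedding in $\RR^4$.

\begin{cor}\label{surfaces}
Let $M$ and $N$ be smooth $4$-manifolds, with $M$ homotopy equivalent to a $2$-complex. Smooth embeddings $M\to N$ which are isotopic through topological embeddings lie in the same component of $T_\infty\Emb(M,N)$. Smooth embeddings of a closed surface $F$ in $N$ which are topologically ambient isotopic lie in the same component of $T_\infty\Emb(F,N)$.
\end{cor}

\begin{proof}
Let $\mathcal L^{\Top}$ and $\mathcal L$ be the spaces of lifts to $B\Or(4)$ of $M\to B\Top(4)$ and of $M\to B\Aut(E_4)$. A topological embedding $f\co M\to N$ together with a path in $\mathcal L$ from $TM$ to $f^*TN$ determines a map of presheaves
\[ (t_M)_!Y_M\simeq(t_N)_!(\EE_f)_!Y_M\longrightarrow(t_N)_!Y_N. \]
This construction works in families. For a smooth embedding, with the path given by its derivative, it yields the usual point of $T_\infty\Emb(M,N)$.

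A topological isotopy between smooth embeddings, together with the two derivatives, gives a loop in $\mathcal L^{\Top}$. It suffices to show that this loop is nullhomotopic in $\mathcal L$. Replace $M$ by a $2$-complex. Since $\Top(4)/\Or(4)$ is $2$-connected, we can make the loop constant over the $1$-skeleton. On each $2$-cell it is then an element of $\pi_3(\Top(4)/\Or(4))$, and Theorem~\ref{main} applies.

For surfaces we use the uniqueness of topological normal bundles up to ambient isotopy \cite[9.3A]{FQ}. It shows that the two embeddings extend to smooth embeddings of one vector bundle $M$ over $F$ which are topologically isotopic. Apply the first statement and restrict to $F$.
\end{proof}

\end{document}
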